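\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate,1]{label=\normalfont(\roman*)}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\hook}{\mathbin{\lrcorner}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Exceptional holonomy with a prescribed circle fixed set}
\author{Claude}
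\date{Autonomous unpublished manuscript}

\begin{abstract}
We study complete manifolds of exceptional holonomy with a circle symmetry
whose orbits have finite length at infinity. We show that every asymptotically
conical coassociative submanifold of $\bR^7$ is the fixed set of such an action
on a $\Spin(7)$-manifold with orbit space $\bR^7$. The metric is modelled on
flat space far from the submanifold and on the Taub-NUT metric transverse to it.
We then specialise to special Lagrangian submanifolds of $\bC^3$, and obtain
holonomy $G_2$ for every asymptotically conical one other than a plane. This
establishes, for these submanifolds and for short circles, the predicted lift
of D6-branes to M-theory. Finally, we show that compact symmetry groups of the
submanifold lift, and give examples.
\end{abstract}

\maketitle

\section{Introduction}

A circle of symmetries can reduce a Ricci-flat geometry to a picture in
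Euclidean space. The basic instance is the construction of Gibbons \& Hawking
\cite{GH}. Any finite subset of $\bR^3$ is the fixed set of a circle acting on a
complete hyperK\"ahler four-manifold, with orbit space $\bR^3$ and orbits of
finite length at infinity. For holonomy $G_2$ and $\Spin(7)$, string theory
predicts what should replace the finite set. A D6-brane on a special Lagrangian
submanifold of $\bC^3$, or on a coassociative submanifold of $\bR^7$, should
lift to a complete metric of exceptional holonomy that resembles the Taub-NUT
metric transverse to the brane. See Gomis \cite{Gomis}, Atiyah \& Witten
\cite{AW} and Gukov, Sparks \& Tong \cite{GST}. Much of the evidence is
topological: the manifolds of Bryant \& Salamon \cite{BS} have circle actions
with fixed sets of the predicted type, but their orbits are not of bounded
length.

Many complete examples with a circle of finite length at infinity are now
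known. Those of cohomogeneity one include the metrics of Brandhuber, Gomis,
Gubser \& Gukov \cite{BGGG}, of Cveti\v{c}, Gibbons, L\"u \& Pope \cite{CGLP}
and of Foscolo, Haskins \& Nordstr\"om \cite{FHN-coh}. The last authors also
construct $G_2$-metrics on circle bundles over asymptotically conical
Calabi-Yau manifolds \cite{FHN-bundle}, and develop a general theory of such
ends \cite{FHN-ALC}. There are $\Spin(7)$-analogues due to Foscolo
\cite{Foscolo} and Cavalleri \cite{Cavalleri}. In all these cases the fixed set
of the circle is empty or compact. Non-compact fixed sets occur in Li's
Taub-NUT type Calabi-Yau metrics \cite{Li}, where the Monge-Amp\`ere equation
is available. To our knowledge, no curved non-compact brane has been lifted to
a metric of exceptional holonomy with a circle of finite length at infinity.

In this paper we prove the prediction for every embedded, asymptotically
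conical brane, provided the circle is short compared with the size of the
brane. No symmetry of the brane is assumed, and there is no condition on its
topology, its rate of convergence or its deformation theory. A coassociative
submanifold gives holonomy $\Spin(7)$ whenever its asymptotic cone spans
$\bR^7$ (Theorem~\ref{thm:Spin7}). A special Lagrangian submanifold gives
holonomy $G_2$ unless it is a plane (Theorem~\ref{thm:G2}).

Our setting is related to the work of Madsen \& Swann \cite{MS} on multi-toric
geometries. They use the isotropy representations and the multi-moment map to
confine the special orbits to a graph with straight edges in the orbit space,
and thereby exclude certain group actions. They reach the smaller holonomy
groups by taking products inside $\Spin(7)$-geometry. We also use
products, but have a single circle, and obtain existence. Straightness of the
edges corresponds to the vanishing of a closed three-form on the image of the fixed
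set, and we show that this condition allows closed forms to be lifted from the
orbit space. Working in dimension eight throughout means that all our linear
problems are of one kind: find a closed form with a given self-dual part.

The analysis is a matched expansion followed by a perturbation. The fibrewise
corrections are inspired by those that Joyce \& Karigiannis \cite{JK} make for
families of Eguchi-Hanson spaces. The corrections on the orbit space involve
the deformation operator of McLean \cite{McLean}. The last step is a non-compact
version of the $L^2$ method of Joyce \cite{Joyce}.

We first recall the geometries and the Taub-NUT model.
Section~\ref{sec:actions} constructs the manifold and its circle action, and
\S\ref{sec:linear} solves the linear problems. The $\Spin(7)$-metrics are
produced in \S\ref{sec:Spin7} and specialised to $G_2$ in \S\ref{sec:G2}. In
\S\ref{sec:examples} we lift symmetries of the brane and describe examples.

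\section{A circle-invariant hierarchy}
\label{sec:hierarchy}

Let $e^4,\dots,e^7$ be the standard coframe of $\bR^4$, and put
\[
\omega_1=e^{45}+e^{67},\quad \omega_2=e^{46}+e^{75},\quad
\omega_3=e^{47}+e^{56}.
\]
Write $y$ for the coordinates on the first factor of $\bR^7=\bR^3\times\bR^4$.
Summing over cyclic permutations $(ijk)$ of $(123)$, the flat $G_2$-structure
and its dual are
\begin{equation}\label{eq:G2}
\varphi_0=dy_{123}-\sum dy_i\wedge\omega_i,\qquad
\psi_0=e^{4567}-\sum dy_{jk}\wedge\omega_i .
\end{equation}

\emph{$\Spin(7)$-structures.}
A four-form in dimension eight is \emph{admissible} if it is pointwise
equivalent to $\Phi_0=e^0\wedge\varphi_0+\psi_0$. It then determines a metric
and an orientation. If it is closed, the structure is \emph{torsion-free}: the
holonomy lies in $\Spin(7)$ and the metric is Ricci-flat.

We use the following facts from Joyce \cite[Chapter~10]{Joyce}. The self-dual
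four-forms split as $\Lambda^4_1+\Lambda^4_7+\Lambda^4_{27}$. The
anti-self-dual ones are the images of $\Phi_0$ under the infinitesimal action
of trace-free symmetric endomorphisms. The normal space to the orbit
$\GL(8,\bR)\Phi_0$ is $\Lambda^4_{27}$. So a neighbourhood of the orbit has a
smooth equivariant retraction $\Theta$ onto it, for which the \emph{error}
\[
E(\Phi)=\Phi-\Theta(\Phi)
\]
is of type $\Lambda^4_{27}$ with respect to $\Theta(\Phi)$. At an admissible
form the derivative of $E$ is the projection to $\Lambda^4_{27}$. In
particular, it annihilates anti-self-dual forms.

\emph{Calibrated submanifolds.}
A four-manifold $N\subset\bR^7$ is \emph{coassociative} if $\varphi_0|_N=0$,
see Harvey \& Lawson \cite{HL}. It is then minimal, and is oriented by
$\psi_0$. Any oriented orthonormal coframe of $N$ determines a normal frame in
which \eqref{eq:G2} holds along $N$. The map $v\mapsto(v\hook\varphi_0)|_N$
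identifies normal vectors with self-dual two-forms.

We may also write $\bR^7=\bR\times\bC^3$ and
$\varphi_0=dt\wedge\omega+\im\Omega$, with $\omega$ and $\Omega$ the standard
K\"ahler and complex volume forms. Then $L\subset\bC^3$ is \emph{special
Lagrangian} exactly when $\bR\times L$ is coassociative.

\emph{The Taub-NUT model.}
Let the circle act on $X=\bC^2$ by scalars, with generator $U$ and with the
Hopf map $y\colon X\to\bR^3$ as quotient. Put $V=1+1/(2|y|)$, and let
$\theta_0$ be the standard connection form on $X\setminus\{0\}$, so
$d\theta_0=-{*}dV$. The metric and two-forms
\[
g_X=V^{-1}\theta_0^2+V|dy|^2,\qquad
\kappa_i=\theta_0\wedge dy_i+V\,dy_{jk}
\]
extend to a complete hyperK\"ahler structure on $X$. The group $\SU(2)$ acts by
isometries, and rotates $y$ and $\kappa$ in the same way. On $\bR^4\times X$ we
have the closed admissible form
\begin{equation}\label{eq:model}
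\Phi_X=V\theta_0\wedge dy_{123}-\sum\kappa_i\wedge\omega_i+e^{4567}.
\end{equation}
It differs from $\theta_0\wedge\varphi_0+\psi_0$ by a multiple of $V-1$.

\subsection{The image of the fixed set}

Suppose a circle preserves a $\Spin(7)$-structure and fixes a four-manifold. By
\cite[\S3]{MS}, its isotropy representation is $\bR^4+\bC^2$, with the circle
acting through $\SU(2)$. This is the representation in the model above. There
the closed form $U\hook\Phi_X=\varphi_0+(V-1)dy_{123}$ lives on the orbit
space, and its regular part $\varphi_0$ vanishes on the image of the fixed set.

In a multi-toric geometry there are three more commuting symmetries.
Contracting $U\hook\Phi$ with pairs of them gives the differentials of three
multi-moment maps. These maps are constant along the fixed set, whose image is
therefore a straight edge \cite[\S2.1]{MS}. With only the circle, the condition
that remains is $\varphi_0|_N=0$. We take this as the hypothesis of our
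construction.

A properly embedded submanifold $L^m\subset\bR^n$, not necessarily connected,
is \emph{asymptotically conical} if the following holds. There is a cone $C$
over a compact embedded submanifold of $S^{n-1}$ such that, outside a compact
set, $L$ is the graph over $C$ of a normal field $v$ with
$|\nabla^kv|=O(r^{\lambda-k})$ for all $k$ and some $\lambda<1$. We treat two
cases together.
\begin{enumerate}[label=\normalfont(\Alph*)]
\item $L\subset\bR^7$ is coassociative and asymptotically conical, $N=L$, and
  $(m,n)=(4,7)$.
\item $L\subset\bC^3$ is special Lagrangian and asymptotically conical,
  $N=\bR\times L$, and $(m,n)=(3,6)$.
\end{enumerate}
In case (B) every object is taken to be invariant under translation in $t$.
Decay and compact support then refer to the factor $\bC^3$, and for $L^2$
statements we make $t$ periodic with period one.

\section{Circle actions over \texorpdfstring{$\bR^7$}{R7}}
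\label{sec:actions}

We keep the length of the circle equal to $2\pi$ and replace $L$ by its dilate
$RL$, with $R$ large. The symbols $L$ and $N$ now denote the dilated
submanifolds. \emph{All constants are independent of $R$.} For $z\in\bR^n$ put
\[
\varrho=(R^2+|z|^2)^{1/2},\qquad \delta=1+\dist(z,L),
\]
so $1\leqslant\delta\leqslant C\varrho$. A tensor $f$ on $\bR^7$ or on $N$ has
\emph{order} $p$ if $|\nabla^kf|\leqslant C\varrho^{p-k}$.

We adopt one convention about derivatives. In each construction below, bounds
on $k$ derivatives of the output require bounds on only finitely many
derivatives of the input. We perform finitely many constructions, starting from
data that satisfy their bounds for all $k$. So we do not record how many
derivatives are in use. All the forms involved are smooth.

Two standard facts about Euclidean space will be needed. Dilation reduces both
to $R=1$.
\begin{enumerate}[label=\normalfont(E\arabic*)]
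\item A closed form of order $-p$, with $1<p<n$, has a primitive of order
  $1-p$. It is given by convolution with the kernel of $d^*\Delta^{-1}$.
\item If $p<n$ is not an integer, the Laplacian has a bounded linear right
  inverse taking order $-p$ to order $2-p$. One uses the Newton kernel, with a
  Taylor polynomial subtracted when $p<2$. This also holds on $\bR^3$, for
  $p<3$.
\end{enumerate}

\emph{Tubular neighbourhoods.}
As $L$ is asymptotically conical, there is a $c>0$ such that the normal vectors
of length less than $4c\varrho$ form a tubular neighbourhood $W$ of $N$, with
uniformly bounded geometry at the scale $\varrho$. Let $\chi$ be a radial
cut-off of order zero, equal to one on vectors of length at most $c\varrho$ and
to zero beyond $2c\varrho$.

Cover $N$ by balls $D_j$ with bounded overlaps and with radii comparable to
$\varrho$. Give each an oriented orthonormal coframe $e^4,\dots,e^7$ of order
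zero. In case (B) we use products of $\bR$ with balls in $L$, and $e^4=dt$. The
associated normal frames give coordinates $(x,y)\in D_j\times\bR^3$ on
$W_j=W|_{D_j}$. In these coordinates \eqref{eq:G2} holds at the points of $N$.
Write $\chi=\sum\chi_j$, and choose $\chi_j'$ equal to one on the support of
$\chi_j$. Both $\chi_j$ and $\chi_j'$ are to have order zero and support in
$W_j$.

Let $K$ be the homotopy operator for the contraction of the fibres of $W$. If
$\alpha$ is closed of order $p$ and $\alpha|_N=0$, then $\alpha=dK\alpha$. The
form $K\alpha$ has order $p+1$ and is zero at each point of $N$.

\emph{The manifold.}
The normal connection lifts to an $\SU(2)$-connection on $D_j\times X$. Extend
$\theta_0$ by zero on its horizontal distribution. The result is
\[
\theta_j=\theta_0+\sum_i\frac{y_i}{|y|}\,a_i,
\]
where the $a_i$ are one-forms of order $-1$ on $D_j$. A change of coframe
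rotates the normal frame, and a lift of this rotation to $\SU(2)$ identifies
the corresponding forms $\theta_j$. So the $d\theta_j$ define a closed two-form
$F_W$ on $W\setminus N$, with integral $2\pi$ over each normal sphere.

The form $d\chi\wedge F_W$ is smooth on $\bR^7$, closed and of order $-3$. Let
$\zeta_0$ be its primitive from (E1), and put $F=\chi F_W-\zeta_0$. This is
closed on $\bR^7\setminus N$. That space is simply connected and its second
homology is generated by the normal spheres. Hence $F$ is the curvature of a
connection $\theta$ on a circle bundle over it.

On $W_j$, the difference $F-F_W$ is smooth, closed and of order $-2$. It
therefore equals $dA_j$, with $A_j$ smooth of order $-1$. Over $W_j\setminus N$
we may now identify our bundle with an open subset of
$D_j\times(X\setminus\{0\})$, in such a way that $\theta=\theta_j+A_j$. Two
such identifications differ by the $\SU(2)$-valued function above and by a
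circle-valued function $e^{iu}$ with $du=\pm(A_j-A_k)$. Both are smooth across
$N$. Adding the sets $D_j\times\{0\}$ thus gives a smooth eight-manifold $M$
with a circle action. Its orbit map $\pi\colon M\to\bR^7$ is smooth, its fixed
set is a copy of $N$, and the action is free elsewhere. We call the open
subsets $\pi^{-1}(W_j)\subset D_j\times X$ \emph{charts}.

In case (B) these data are pulled back from $\bC^3$, so $M=\bR\times M^7$. Up
to equivariant diffeomorphism, $M$ does not depend on $R$.

\begin{lemma}\label{lem:top}
The manifold $M$ is simply connected, and
$\widetilde H^k(M;\bZ)\cong\widetilde H^{k-2}(L;\bZ)$.
\end{lemma}

\begin{proof}
The group $\pi_1(M\setminus N)$ is generated by an orbit, and an orbit
contracts to a fixed point in $M$. For $k\geqslant1$, the Smith-Gysin sequence
\[
H^k(\bR^7)\to H^k(M)\to H^{k-1}(\bR^7,N)\to H^{k+1}(\bR^7)
\]
gives the second statement, as in \cite{AW}.
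\end{proof}

\emph{Weights.}
From now on all forms on $M$ are circle-invariant. In a chart, the coframe
$e^4,\dots,e^7$ turns a form into a family, parametrised by $x\in D_j$, of
forms on $\bR^4\times X$ that are constant along $\bR^4$. Let $w$ be a product
of powers of $\delta$ and $\varrho$. We write $\alpha=O(w)$ if
\[
|\partial_x^k\nabla_X^l\alpha|\leqslant Cw\varrho^{-k}\delta^{-l}
\]
in each chart, and if $\alpha=\theta\wedge\alpha_1+\alpha_2$, with $\alpha_i$
basic and $|\nabla^k\alpha_i|\leqslant Cw\varrho^{-k}$, on the region where
$\chi<1$. On that region $\delta$ is comparable to $\varrho$, so the two
conditions are consistent. We use the same notation for invariant forms on
$\bR^4\times X$, with $\delta=1+|y|$.

The transition functions have derivatives of order $-1$, and the generators of
the $\SU(2)$-action on $X$ are $O(\delta)$. So these classes do not depend on
the choice of charts. Write $\Phi_j$ for the admissible form \eqref{eq:model}
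in the $j$th chart, and $d_X$ for the differential along $X$. The following
rules are immediate from the definitions.
\begin{enumerate}[label=\normalfont(W\arabic*)]
\item Weights multiply under products. If $\alpha=O(w)$, then
  $d\alpha=O(w/\delta)$, and in a chart $d\alpha=d_X\alpha+O(w/\varrho)$.
\item A form of order $p$ on $\bR^7$ pulls back to a form that is
  $O(\varrho^p)$. If it vanishes to order $k$ at the points of $N$, it is
  $O(\varrho^{p-k}\delta^k)$.
\item On overlaps, $\Phi_j-\Phi_k=O(\delta/\varrho)$.
\end{enumerate}

Let $h$ be a smooth function of $|y|=\dist(\,\cdot\,,N)$ that is zero for
$|y|\leqslant1/2$ and one for $|y|\geqslant1$. Then $\vartheta=h\theta$ is
smooth on $M$. It satisfies $\vartheta=O(1)$ and $d\vartheta=O(\delta^{-2})$,
and in a chart $\vartheta=h\theta_0+O(\varrho^{-1})$. Put
\[
\Phi_\flat=\vartheta\wedge\varphi_0+\psi_0 .
\]
Where $\delta\geqslant2$ this is admissible, with metric $\theta^2+g_0$, for
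$g_0$ the Euclidean metric. It is not closed. The condition on the fixed set is
what allows us to repair this.

\begin{lemma}\label{lem:lift}
Let $\varphi$ and $\psi$ be closed forms on $\bR^7$ of degrees three and four
and of order $-a$, where $0\leqslant a<3$. Suppose $\varphi|_N=0$. Then there
is a form $\zeta$ of order $-a-1$ on $\bR^7$ such that
\[
\ell(\varphi,\psi)
=\vartheta\wedge\varphi+\psi-\chi\,d\vartheta\wedge K\varphi+\zeta
\]
is closed on $M$. Moreover,
$\ell(\varphi,\psi)=\vartheta\wedge\varphi+\psi+O(\varrho^{-a}\delta^{-1})$.
\end{lemma}

\begin{proof}
Since $dK\varphi=\varphi$, the differential of the first three terms is
\[
(1-\chi)F\wedge\varphi-d\chi\wedge F\wedge K\varphi .
\]
This is a closed form on $\bR^7$ that vanishes near $N$ and has order $-a-2$.
As $1<a+2<n$, we obtain $\zeta$ from (E1). The estimate follows from
$K\varphi=O(\varrho^{-a}\delta)$, which is (W2).
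\end{proof}

\section{Closed forms with given self-dual part}
\label{sec:linear}

Consider forms of middle degree on an oriented Riemannian manifold of dimension
four or eight. We write $\alpha^\pm$ for the self-dual and anti-self-dual parts
of $\alpha$. If $*u=\pm u$, then $d^*du=\pm{*}dd^*u$, so
\begin{equation}\label{eq:half}
(dd^*u)^\pm=\tfrac12\Delta u .
\end{equation}
For square-integrable data there is no need to invert $\Delta$.

\begin{lemma}\label{lem:L2}
On a complete manifold there is a linear map $\Gamma$ from $L^2$ forms of
middle degree to closed $L^2$ forms, such that $(\Gamma\alpha)^+=\alpha^+$ and
$\|\Gamma\alpha\|_{L^2}\leqslant2\|\alpha\|_{L^2}$. It commutes with
orientation-preserving isometries.
\end{lemma}

\begin{proof}
In the $L^2$ Hodge decomposition the Hodge star exchanges the closures of the
exact and coexact forms. So $\alpha^+=\alpha_0+\alpha_1+{*}\alpha_1$, with
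$\alpha_0$ harmonic and self-dual and $\alpha_1$ in the closure of the exact
forms. Put $\Gamma\alpha=\alpha_0+2\alpha_1$.
\end{proof}

Note that $d\Gamma\alpha=0$ and $d{*}\Gamma\alpha=2\,d\alpha^+$, so interior
elliptic estimates apply to $\Gamma\alpha$. Reversing the orientation gives a
map $\Gamma^-$ that preserves anti-self-dual parts.

\begin{lemma}\label{lem:N}
There is a discrete set $P\subset\bR$ with the following property. If $p>-m/2$
and $p\notin P$, then any two-form $\beta$ of order $p$ on $N$ is the sum of a
closed form and a self-dual form, each of order $p$.
\end{lemma}

\begin{proof}
By dilation we may take $R=1$. On an asymptotically conical manifold, the Hodge
Laplacian is Fredholm from the weighted H\"older space of order $p+2$ to that
of order $p$, for $p$ outside a discrete set $P$. Its image is the annihilator
of finitely many smooth forms. See Lockhart \& McOwen \cite{LM} and Marshall
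\cite{Marshall}. We apply this to anti-self-dual forms on $N$, which in case
(B) are just one-forms on $L$.

We get $\beta^-=\frac12\Delta u+\alpha$. Here $u$ is anti-self-dual of order
$p+2$, and $\alpha$ lies in a fixed finite-dimensional space of smooth,
compactly supported, anti-self-dual forms. Put $\gamma=dd^*u+\Gamma^-\alpha$.
This is closed, and $\gamma^-=\beta^-$ by \eqref{eq:half}. Outside a compact
set, the $L^2$ form $\Gamma^-\alpha$ is closed and coclosed. Interior estimates
on balls of radius comparable to $\varrho$ show that it has order $-m/2$. So
$\gamma$ and the self-dual form $\beta-\gamma$ have order $p$.
\end{proof}

In the next result, forms on $\bR^4\times X$ are invariant under the circle and
under translations of $\bR^4$. Self-duality refers to $\Phi_X$.

\begin{lemma}\label{lem:X}
Let $s<1$ and let $\alpha=O(\delta^{-s})$ be a four-form on $\bR^4\times X$.
\begin{enumerate}
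\item If $\alpha$ is closed and its $e^{4567}$-component is zero, then
  $\alpha=d\sigma$ with $\sigma=O(\delta^{1-s})$.
\item If $s$ is not an integer, then there is a $\sigma=O(\delta^{1-s})$ with
  $(d\sigma)^+=\alpha^+$.
\end{enumerate}
In both cases $\sigma$ depends linearly and boundedly on $\alpha$.
\end{lemma}

\begin{proof}
(i) Let $m_\tau$ be multiplication by $\sqrt\tau$ on $X=\bC^2$. It sends $y$ to
$\tau y$ and preserves $\theta_0$. With $Z$ its generator, the Poincar\'e lemma
gives the primitive
\[
\sigma=\int_0^1 m_\tau^*(Z\hook\alpha)\,\frac{d\tau}{\tau}.
\]
The estimate is standard on $|y|\leqslant1$, so let $|y|\geqslant1$. The
formula for $g_X$ shows that $m_\tau$ does not increase lengths. Hence the form
$m_\tau^*(Z\hook\alpha)$ is bounded at $y$ by $C(\tau|y|)^{1/2}$ when
$\tau|y|\leqslant1$, and by $C(\tau|y|)^{1-s}$ otherwise. The operators
$|y|\partial_{y_i}$, acting on coefficients in the coframe $\theta_0,dy,e$,
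commute with dilation and preserve these bounds. As $s<1$, the integral is
$O(\delta^{1-s})$.

(ii) On $|y|\geqslant1/2$, the coframe $\theta_0,dy,e$ identifies invariant
forms with functions from $\bR^3$ to $\Lambda^*\bR^8$. Let $d_0$, $d_0^*$ and
$(\,\cdot\,)^{+_0}$ be the flat operators on such functions. Then $d-d_0$ is
algebraic and $O(\delta^{-2})$, and the two Hodge stars differ by
$O(\delta^{-1})$.

Use (E2) on $\bR^3$ to solve $\Delta u=2h\alpha^{+_0}$ with
$u=O(\delta^{2-s})$ self-dual, and put $\sigma_1=h\,d_0^*u$. By
\eqref{eq:half},
\[
\sigma_1=O(\delta^{1-s}),\qquad (\alpha-d\sigma_1)^+=O(\delta^{-s-1}).
\]
This step works for any non-integer exponent less than two. Repeating it
finitely often leaves a self-dual remainder $\alpha'=O(\delta^{-2})$, which is
square-integrable on $(\bR^4/\bZ^4)\times X$.

The closed form $\Gamma\alpha'$ is invariant. Its coefficients satisfy an
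elliptic system on $\bR^3$, and interior estimates on balls of radius $|y|/2$
give $\Gamma\alpha'=O(\delta^{-3/2})$. Its $e^{4567}$-component is constant and
decays, so is zero. Part (i) now gives a primitive that is $O(\delta^{1-s})$,
and we add this to the forms already found.
\end{proof}

\section{Complete \texorpdfstring{$\Spin(7)$}{Spin(7)}-manifolds}
\label{sec:Spin7}

We work with closed forms throughout, and make them admissible in stages. Call
a closed four-form $\Phi$ on $M$ an \emph{approximation} if
\begin{equation}\label{eq:approx}
\Phi=\Phi_j+O\bigl((\delta/\varrho)^{1/8}\bigr)\ \text{in each chart},\qquad
\Phi=\Phi_\flat+O(\delta^{-3/4}).
\end{equation}
Use the first estimate where $\delta\leqslant\varrho^{1/2}$ and the second
elsewhere. We see that $\Phi$ is everywhere within $C\varrho^{-1/16}$ of an
admissible form. So $\Theta(\Phi)$ and $E=E(\Phi)$ are defined for large $R$.
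The metric of $\Theta(\Phi)$ is complete, and has bounded geometry uniformly in
$R$.

Let $\Pi$, $\Pi_j$ and $\Pi_\flat$ be the projections to $\Lambda^4_{27}$
defined by $\Theta(\Phi)$, $\Phi_j$ and $\Phi_\flat$. They depend smoothly on
the admissible form, so
\begin{equation}\label{eq:proj}
\Pi=\Pi_j+O\bigl((\delta/\varrho)^{1/8}\bigr)\ \text{in each chart},\qquad
\Pi=\Pi_\flat+O(\delta^{-3/4})\ \text{for }\delta\geqslant2 .
\end{equation}
We measure errors with the weights
\[
w_{a,b}=\delta^{-a}(\delta/\varrho)^b,\qquad a\geqslant3/4,\quad b\geqslant1/8 .
\]
The class $O(w_{a,b})$ shrinks as either index increases, and
$w_{a,a}=\varrho^{-a}$. Suppose that $\xi$ is closed and that $E$ and $\xi$ are
both $O(w_{a,b})$. Then $\Phi+\xi$ is again an approximation. Since $\Pi E=E$,
Taylor's theorem gives
\begin{equation}\label{eq:Taylor}
E(\Phi+\xi)=\Pi(E+\xi)+O(w_{a,b}^2).
\end{equation}

\subsection{Approximate solutions}

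\begin{lemma}\label{lem:first}
There is an approximation with $E=O(w_{49/64,\,1/8})$.
\end{lemma}

\begin{proof}
As $N$ is coassociative, Lemma~\ref{lem:lift} provides the closed form
$\ell(\varphi_0,\psi_0)=\Phi_\flat+O(\delta^{-1})$. When $N$ is a plane, the
analogous form on $\bR^4\times X$ is
\[
\Phi'=h\theta_0\wedge\varphi_0+\psi_0-d(h\theta_0)\wedge\lambda,\qquad
\lambda=\tfrac13\sum y_i\,dy_{jk}-\sum y_i\omega_i .
\]
Write $\Phi_j'$ for this expression in the $j$th chart. By (W2), $\varphi_0$
and $\psi_0$ are given there by \eqref{eq:G2} up to $O(\delta/\varrho)$, and
$K\varphi_0=\lambda+O(\delta^2/\varrho)$. Also
$d\vartheta=d_X(h\theta_0)+O(\varrho^{-1}\delta^{-1})$. Hence
\[
\ell(\varphi_0,\psi_0)=\Phi_j'+O(\delta/\varrho).
\]

The form $\Phi_X-\Phi'$ is closed, is $O(\delta^{-1})$ and has no
$e^{4567}$-component. By Lemma~\ref{lem:X}(i) it has a primitive
$\sigma=O(\delta^{1/8})$. Let $\sigma_j$ be this primitive in the $j$th chart,
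and put
\[
\Phi=\ell(\varphi_0,\psi_0)+\sum_j d(\chi_j\sigma_j).
\]
Then $\Phi=\Phi_\flat+O(\delta^{-7/8})$. By (W1),
$d(\chi_j\sigma_j)=\chi_j(\Phi_j-\Phi_j')+O(\delta^{1/8}/\varrho)$. Together
with (W3), this gives $\Phi=\Phi_j+O(\delta/\varrho)$ in each chart.

Thus $\Phi$ is an approximation, and $E$ is both $O(\delta/\varrho)$ and
$O(\delta^{-7/8})$. Take the geometric mean of these bounds with exponents
$1/8$ and $7/8$.
\end{proof}

We have two ways of improving an approximation. The first works on the Taub-NUT
fibres and raises $b$.

\begin{lemma}\label{lem:inner}
Suppose $E=O(w_{a,b})$, where $s=a-b$ is less than one and is not an integer.
Then there is a closed $\xi=O(w_{a,b})$ with $E(\Phi+\xi)=O(w_{a,b+1/8})$.
\end{lemma}

\begin{proof}
Write $w=w_{a,b}=\varrho^{-b}\delta^{-s}$. For each $x\in D_j$, extend
$\chi_jE$ by zero to $\bR^4\times X$ and apply Lemma~\ref{lem:X}(ii). We get
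$\sigma_j$ such that $\chi_jE+d_X\sigma_j$ is anti-self-dual for $\Phi_j$. The
solution operator is linear and independent of $x$, so it commutes with
$\partial_x$. Hence $\sigma_j=O(\delta w)$.

Put $\xi=\sum d(\chi_j'\sigma_j)$. By (W1),
\[
E+\xi=(1-\chi)E+\sum_j\chi_j'\,(\chi_jE+d_X\sigma_j)+O(w\delta/\varrho).
\]
The first term is supported where $\delta$ is comparable to $\varrho$, so it is
also $O(w\delta/\varrho)$. The $j$th term of the sum is $O(w)$ and is
annihilated by $\Pi_j$. Now \eqref{eq:proj} gives
$\Pi(E+\xi)=O(w_{a,b+1/8})$, and the result follows from \eqref{eq:Taylor}.
\end{proof}

The second works on the orbit space and raises $a$. In it, how large $b-a$ has
to be depends only on the number of derivatives required in the conclusion.

\begin{lemma}\label{lem:outer}
Suppose $a<1+m/2$ is not an integer and $1-a\notin P$. If $E=O(w_{a,b})$ with
$b-a$ sufficiently large, then there is a closed $\xi=O(\varrho^{-a})$ with
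\[
E(\Phi+\xi)=O(\varrho^{-a}\delta^{-3/4})=O(w_{a+3/4,\,a}).
\]
\end{lemma}

\begin{proof}
Write $hE=\theta\wedge E_1+E_2$. The $E_i$ are smooth forms on $\bR^7$, and
their $k$th derivatives are bounded by
$C\varrho^{-a}(\delta/\varrho)^{b-a}\delta^{-k}$. For $k\leqslant b-a$ this is
at most $C\varrho^{-a-k}$. So $E_0=e^0\wedge E_1+E_2$ is a form of order $-a$
on the flat space $\bR\times\bR^7$, constant along the first factor.

By (E2) there is a self-dual $u$ of order $2-a$ with $\Delta u=-2E_0^+$. Put
\[
\sigma=d^*u=e^0\wedge\beta+\sigma',
\]
where $\beta$ and $\sigma'$ are forms of order $1-a$ on $\bR^7$. By
\eqref{eq:half}, the form $E_0+d\sigma$ is anti-self-dual, so has no
$\Lambda^4_{27}$-component.

To lift $d\sigma$ we need $d\beta|_N=0$. As $1-a>-m/2$, Lemma~\ref{lem:N} lets
us write
\[
\beta|_N=\gamma+(v\hook\varphi_0)|_N ,
\]
with $\gamma$ closed and $v$ a normal field of order $1-a$. Extend $v$ to be
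constant on the fibres of $W$ and multiply it by $\chi$. Now replace $\sigma$
by
\[
\sigma+v\hook\Phi_0
=e^0\wedge(\beta-v\hook\varphi_0)+\sigma'+v\hook\psi_0 .
\]
This changes $d\sigma$ by the Lie derivative $\mathcal L_v\Phi_0$. That form is
tangent to the $\GL(8,\bR)$-orbit of $\Phi_0$, so the
$\Lambda^4_{27}$-component of $E_0+d\sigma$ is still zero. However, we now have
\[
d\sigma=e^0\wedge\varphi+\psi,\qquad \varphi|_N=-d\gamma=0,
\]
with $\varphi$ and $\psi$ closed and of order $-a$.

Since $a<3$, Lemma~\ref{lem:lift} applies, and we put
$\xi=\ell(\varphi,\psi)$. Where $\delta\geqslant2$, replacing $e^0$ by $\theta$
shows that $\Pi_\flat(E+\xi)=O(\varrho^{-a}\delta^{-1})$. By \eqref{eq:proj} we
get $\Pi(E+\xi)=O(\varrho^{-a}\delta^{-3/4})$ there. Where $\delta\leqslant2$
this estimate holds because $E$ and $\xi$ are $O(\varrho^{-a})$. Now use
\eqref{eq:Taylor} with the weight $w_{a,a}$.
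\end{proof}

We combine these steps as follows. Choose non-integers $a_1<\dots<a_q$, with
$1-a_i\notin P$, such that
\[
\tfrac34\leqslant a_1\leqslant\tfrac{49}{64},\qquad
a_{i+1}\leqslant a_i+\tfrac34,\qquad
\tfrac m2+\tfrac34<a_q<\tfrac m2+1 .
\]
Suppose we have an approximation with $E=O(w_{a_i,b})$ and $a_i-b<1$. For $i=1$
this is given by Lemma~\ref{lem:first}. Repeated use of Lemma~\ref{lem:inner}
makes $b$ as large as we wish. (Whenever $a_i-b$ is an integer, first lower $b$
by $1/16$.) Lemma~\ref{lem:outer} then gives $E=O(w_{a_i+3/4,a_i})$. For $i<q$
this implies $E=O(w_{a_{i+1},a_i})$, so the process continues.

The number of derivatives needed at each stage, and hence the number of uses of
Lemma~\ref{lem:inner}, is determined by the later stages alone. We may
therefore fix these numbers in reverse order, independently of $R$. The outcome
is an approximation with
\[
E=O(\varrho^{-a_q}\delta^{-3/4}).
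\]
The integral of $\delta^{-3/2}$ over $r\leqslant\varrho\leqslant2r$ is at most
$Cr^{m+3/2}$, because $L$ has dimension $m$ and codimension three. Summing over
$r=2^iR$, we find for the Sobolev norm that
\begin{equation}\label{eq:small}
\|E\|_{H^7}^2\leqslant CR^{m+3/2-2a_q}\longrightarrow0
\qquad\text{as }R\to\infty .
\end{equation}

\subsection{Exact solutions}

Give $M$ the metric of $\Theta(\Phi)$. By uniformly bounded geometry, the
following hold with constants independent of $R$. The space $H^7$ is closed
under products and embeds in $C^2$, and its elements tend to zero in $C^2$ at
infinity. The map $\Gamma$ of Lemma~\ref{lem:L2} is bounded on $H^7$, by
interior estimates on balls of a fixed radius.

An anti-self-dual four-form $\eta$ is the infinitesimal action on
$\Theta(\Phi)$ of a unique trace-free symmetric endomorphism $A$. The
admissible form obtained by acting with $\exp A$ may be written as
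$\Theta(\Phi)+\eta+Q(\eta)$. Here $Q$ is a convergent power series beginning in
degree two, so on the unit ball of $H^7$ we have
\[
\|Q(\eta)-Q(\eta')\|_{H^7}\leqslant
C\bigl(\|\eta\|_{H^7}+\|\eta'\|_{H^7}\bigr)\|\eta-\eta'\|_{H^7}.
\]
The map $1-\Gamma$ takes values in anti-self-dual forms. For large $R$,
estimate \eqref{eq:small} shows that
\[
\eta\longmapsto(1-\Gamma)\bigl(E-Q(\eta)\bigr)
\]
is a contraction on a ball of radius $C\|E\|_{H^7}$ in the invariant
anti-self-dual forms. For its fixed point $\eta$, the form
\[
\widetilde\Phi=\Theta(\Phi)+\eta+Q(\eta)=\Phi-\Gamma\bigl(E-Q(\eta)\bigr)
\]
is both admissible and closed. The operator $d$ has injective symbol on
anti-self-dual forms. Hence $d(\eta+Q(\eta))=dE$ is an overdetermined elliptic
system for the small $C^2$ form $\eta$, and $\eta$ is smooth.

Let $g$ be the metric of $\widetilde\Phi$, and $g_N$ the metric that $N$
inherits from $\bR^7$. The metric $g$ is complete, and \eqref{eq:approx} gives
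\begin{equation}\label{eq:asym}
\begin{aligned}
|g-(\theta^2+g_0)|&\leqslant C\delta^{-3/4}+\varepsilon
&&\text{for }\delta\geqslant2,\\
|g-(g_N+g_X)|&\leqslant C(\delta/\varrho)^{1/8}+\varepsilon
&&\text{in each chart}.
\end{aligned}
\end{equation}
Here $\varepsilon$ is a function that tends to zero at infinity for each $R$,
and tends to zero uniformly as $R\to\infty$. In particular, the generator $U$
of the circle action is bounded.

\subsection{Holonomy}

In case (B), we again let $t$ range over $\bR$ and put $T=\partial/\partial t$.
This is a bounded Killing field. In both cases $M$ is simply connected.

\begin{lemma}\label{lem:parallel}
Suppose $L$ is not a plane. In case \textup{(A)}, $M$ has no non-zero parallel
vector field. In case \textup{(B)}, any parallel unit vector field $Y$ has
$g(Y,T)=\pm1$.
\end{lemma}

\begin{proof}
Two $m$-planes in $\bR^n$ either meet or have a direction in common. As $L$ and
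the link of $C$ are embedded, some component $L'$ of $L$ is not a plane. Let
$C'$ be its asymptotic cone, with the intrinsic metric. If $C'$ were isometric
to $\bR^m$, the minimal submanifold $L'$ would have density one at infinity,
and would be a plane by the monotonicity formula. So the vertex is the unique
singular point of $C'$.

Write $M=\bR^k\times M'$, where $\bR^k$ is the Euclidean de Rham factor. A
bounded Killing field acts on $\bR^k$ by translations. The field $U$ has zeros,
so it acts trivially there. Hence the component $N'$ of the fixed set that
corresponds to $L'$ splits isometrically as $\bR^k\times N''$. By
\eqref{eq:asym}, its tangent cone at infinity is $C'$ in case (A), and
$\bR\times C'$ in case (B). This cone also splits off $\bR^k$, and translations
of $\bR^k$ preserve its singular set. In case (A) it follows that $k=0$.

In case (B), write $Y=\operatorname{grad}f$. The function $Tf=g(Y,T)$ is a
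constant $c_0$. The rescalings of $f|_{N'}$ subconverge to the coordinate
function $f_\infty$ of an isometric splitting of $\bR\times C'$, with
$\partial f_\infty/\partial t=c_0$. The singular set is the $t$-axis, so this
axis is one of the lines of the splitting. Thus $c_0=\pm1$.
\end{proof}

Now consider case (A), and suppose that $L$ is not a plane and that the
holonomy is smaller than $\Spin(7)$. By Lemma~\ref{lem:parallel} and the
theorems of de Rham and Berger, it is $\SU(4)$, $\Sp(2)$ or
$\SU(2)\times\SU(2)$. On each irreducible factor the parallel K\"ahler forms
span a space of dimension one or three. So the circle preserves a parallel
K\"ahler form on $M$.

Let $\mu$ be the corresponding moment map. It is invariant, satisfies
$|d\mu|=|U|$, and is constant on each component of $N$. Hence
$|\mu|\leqslant C\delta$. As $g$ is Ricci-flat, the one-form dual to $U$ is
harmonic, and so is $d\mu$. Thus $\Delta\mu$ is constant. Integrating against
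cut-off functions, and using that $d\mu$ is bounded and that the volume growth
is polynomial, we see that this constant is zero.

Regard $\mu$ as a function on $\bR^7$ and put $\mu_\tau(z)=\mu(\tau z)/\tau$.
Let $\tau\to\infty$. By \eqref{eq:asym}, on compact subsets of
$\bR^7\setminus C$ the $\mu_\tau$ solve equations in divergence form whose
coefficients tend uniformly to those of the Laplacian. Also
$|\nabla\mu_\tau|\to1$ uniformly there. A subsequence therefore converges,
locally uniformly and strongly in $W^{1,2}_{\mathrm{loc}}$, to a harmonic
function $\mu_\infty$ with $|\nabla\mu_\infty|=1$. By the Bochner formula,
$\mu_\infty$ is affine on the connected set $\bR^7\setminus C$. The bound
$|\mu|\leqslant C\delta$ shows that it extends by zero over the cone. So the
cone lies in a hyperplane.

Returning to the undilated submanifold, we have proved the following.

\begin{theorem}\label{thm:Spin7}
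Let $N\subset\bR^7$ be an asymptotically conical coassociative submanifold. For
every sufficiently large $R$ there is a complete, simply-connected
eight-manifold $M$ with a torsion-free $\Spin(7)$-structure preserved by a
circle action, such that:
\begin{enumerate}
\item the orbit space is $\bR^7$, the fixed set is $RN$, and the action is free
  elsewhere;
\item the metric is modelled on $\theta^2+g_0$ far from the fixed set, and on
  the Taub-NUT metric transverse to it, in the sense of \eqref{eq:asym};
\item $\widetilde H^k(M;\bZ)\cong\widetilde H^{k-2}(N;\bZ)$ for all $k$.
\end{enumerate}
If the asymptotic cone of $N$ spans $\bR^7$, then the holonomy is equal to
$\Spin(7)$. \qed
\end{theorem}

Multiplying the metric by $R^{-2}$ keeps the brane $N$ fixed and gives the
circle asymptotic length $2\pi/R$. As $R\to\infty$, these manifolds collapse to
flat $\bR^7$.

\section{Specialisation to \texorpdfstring{$G_2$}{G2}-manifolds}
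\label{sec:G2}

In case (B) we have found a torsion-free $\Spin(7)$-structure on
$\bR\times M^7$ that is invariant under $T$. We did not require it to be a
product, and it remains to show that it is one.

\begin{theorem}\label{thm:G2}
Let $L\subset\bC^3$ be an asymptotically conical special Lagrangian
submanifold. For every sufficiently large $R$ there is a complete,
simply-connected seven-manifold $M^7$ with a torsion-free $G_2$-structure
preserved by a circle action, such that:
\begin{enumerate}
\item the orbit space is $\bC^3$, the fixed set is $RL$, and the action is free
  elsewhere;
\item the metric satisfies \eqref{eq:asym}, with $\bC^3$ and $RL$ in place of
  $\bR^7$ and $N$;
\item $\widetilde H^k(M^7;\bZ)\cong\widetilde H^{k-2}(L;\bZ)$ for all $k$.
\end{enumerate}
The holonomy is equal to $G_2$ unless $L$ is a plane.
\end{theorem}

\begin{proof}
For a plane we take $\bR^3\times X$, so assume that $L$ is not a plane. Both
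model metrics in \eqref{eq:asym} are products with $dt^2$. Hence $|T|$ and
$|dt|$, which are functions on $M^7$, tend to one at infinity. The Bochner
formula shows that $|T|^2$ is subharmonic, so $|T|\leqslant1$. It also shows
that $T$ is parallel if $|T|\equiv1$.

Suppose instead that $|T|=\tau<1$ at some $p\in M^7$. Choose
$\tau<\tau'<1$ and a compact set $D\subset M^7$ outside which
$|dt|\leqslant1/\tau'$. Let $\gamma_i$ be a minimising geodesic from $(0,p)$ to
$(i,p)$. Its length is at most $\tau i$. Suppose that, for some $\Lambda$ and
infinitely many $i$, it meets $\bR\times D$ only within distance $\Lambda$ of
its end points. Integrating $dt$ along it would give
\[
i\leqslant2\Lambda\sup|dt|+(\tau/\tau')\,i ,
\]
which fails for large $i$. So the $\gamma_i$ have points in $\bR\times D$ whose
distances to both end points tend to infinity.

Translate these points to $t=0$ and pass to a limit. We obtain a line in $M$.
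The splitting theorem of Cheeger \& Gromoll \cite{CG} gives a parallel unit
vector field $Y$. By Lemma~\ref{lem:parallel}, $g(Y,T)=\pm1$ everywhere, which
contradicts $\tau<1$.

Thus $T$ is a parallel unit vector field. The form $T\hook\widetilde\Phi$
descends to a torsion-free, circle-invariant $G_2$-structure on the quotient
$M^7$, and $M$ is isometric to the product of $\bR$ with this quotient.
Statements (i)--(iii) follow from the construction, \eqref{eq:asym} and
Lemma~\ref{lem:top}. A parallel unit vector field on $M^7$ would give one on
$M$ orthogonal to $T$, which Lemma~\ref{lem:parallel} excludes. A
simply-connected $G_2$-manifold without parallel vector fields has holonomy
$G_2$, see \cite[Chapter~10]{Joyce}.
\end{proof}

\section{Examples with larger compact symmetry}
\label{sec:examples}

Although the construction uses only the circle, it respects whatever symmetry
the brane has.

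\begin{proposition}\label{prop:sym}
Let $H$ be a compact subgroup of $G_2$ in case \textup{(A)}, or of $\SU(3)$ in
case \textup{(B)}, that preserves $L$. Then the structures of
Theorems~\ref{thm:Spin7} and~\ref{thm:G2} may be chosen to be invariant under a
compact extension $\widehat H$ of $H$ by the circle.
\end{proposition}

\begin{proof}
The form $F$ is $H$-invariant, since $\chi$, $F_W$ and the operator in (E1)
are. Let $\widehat H$ consist of the automorphisms of the circle bundle that
preserve $\theta$ and cover elements of $H$. They carry our charts to charts
with the same bounds. So they extend smoothly to $M$, and preserve the classes
$O(w)$ and the conditions \eqref{eq:approx}.

The two estimates for $\Phi$ in the proof of Lemma~\ref{lem:first} survive
averaging over $\widehat H$. If $\Phi$ is invariant, then so are $E$ and $\Pi$.
The estimates for $\Pi(E+\xi)$ in Lemmas~\ref{lem:inner} and~\ref{lem:outer}
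then survive averaging of $\xi$. Finally, $\Gamma$ and $Q$ are equivariant, so
the fixed point $\eta$ is invariant.
\end{proof}

\begin{example}
The necks of Lawlor \cite{Lawlor} are special Lagrangian copies of
$S^2\times\bR$, each asymptotic to a pair of transverse planes. Up to scale and
rigid motion they form a two-parameter family. Each of them gives complete
metrics of holonomy $G_2$ on a manifold homotopy equivalent to $S^4$. This is
the brane configuration that Atiyah \& Witten \cite{AW} associate to the bundle
of anti-self-dual two-forms on $S^4$. The most symmetric neck is
\[
\{\,zx \mid x\in S^2\subset\bR^3,\ \im z^3=1,\ 0<\arg z<\pi/3\,\}.
\]
It is preserved by $\SO(3)$, so the corresponding metrics may be taken to have
a symmetry group with Lie algebra $\bR+\mathfrak{su}(2)$.
\end{example}

\begin{example}
The special Lagrangian submanifold
\[
\{\,|z_1|^2-1=|z_2|^2=|z_3|^2,\ z_1z_2z_3\in[0,\infty)\,\}\cong S^1\times\bR^2
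\]
of Harvey \& Lawson \cite{HL} is asymptotic to a cone over $T^2$. It is
preserved by the maximal torus of $\SU(3)$. We obtain metrics of holonomy $G_2$
with $T^3$-symmetry, on a manifold homotopy equivalent to $S^3$. These are
multi-toric in the sense of \cite{MS}.
\end{example}

\begin{example}
Write $\bR^7=\im\bH+\bH$. For a suitable such identification, Harvey \& Lawson
\cite{HL} show that
\[
\{\,(s\,qi\bar q,\ r\bar q)\mid q\in\Sp(1),\ r\geqslant0,\
s(4s^2-5r^2)^2=1\,\}
\]
is coassociative. It has two components, each asymptotically conical. The
component $N^+$, on which $4s^2>5r^2$, is an $\bR^2$-bundle over $S^2$. It is
asymptotic to the cone $2s=\sqrt5\,r$, which spans $\bR^7$. The other component
$N^-$ is a copy of $S^3\times\bR$, asymptotic to the union of this cone and the
plane $\bH$.

Theorem~\ref{thm:Spin7} applies to $N^+$, to $N^-$ and to the disjoint union
$N^+\cup\bH$. It gives complete metrics of holonomy $\Spin(7)$ on manifolds
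with the cohomology groups of $S^4$, $S^5$ and $\bC P^2$, respectively. By
Proposition~\ref{prop:sym}, each may be taken to be invariant under an
extension of $\Sp(1)$ by the circle. Brane configurations of this kind are the
subject of Gukov, Sparks \& Tong \cite{GST}.
\end{example}

Our results concern large $R$ only. We do not know whether these families
continue to all $R>0$. Nor does the method cover singular branes, or branes
whose asymptotic cone has a singular link.

\end{document}
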